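\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{tm}{Theorem}[section]
\newtheorem{prop}[tm]{Proposition}
\newtheorem{cor}[tm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[tm]{Remark}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\inv}{^{-1}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\begin{abstract}
We determine the bi-invariant operators on $L^p$, $p\neq 2$, of every simply
connected nilpotent Lie group: they are the Fourier multipliers of the center.
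On an arbitrary simply connected Lie group they are supported in the
centralizer of the nilradical. Both results follow from a support theorem for
invariant operators on homogeneous spaces, which also yields the commutant of
every monomial representation of a nilpotent group on $L^p$.
\end{abstract}

\title[Central Multipliers of Nilpotent Groups]{Central Multipliers on $L^p$ of
Nilpotent Lie Groups and Invariant Operators on Homogeneous Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{43A22, 22E30, 22E25, 42B15}
\keywords{nilpotent Lie group, central multiplier, bi-invariant operator,
monomial representation, Besicovitch set}
\maketitle

\section{Introduction}

An operator on a Lie group is called bi-invariant, or a central multiplier, if
it commutes with all left and all right translations. These operators act by
scalars in the irreducible representations and are the closest relatives of
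the Fourier multipliers of $\bR^n$. On a simply connected nilpotent Lie group
$G$ the orbit method describes them completely in $L^2$: there is one operator
$T_m$ for each bounded measurable function $m$ on $\fg^*$ that is constant on
coadjoint orbits. The basic question of multiplier theory is then: \emph{for
which $m$ is $T_m$ bounded on $L^p(G)$?}

We answer this question for all such $G$ and all $1\leq p<\infty$, $p\neq2$.
The operator $T_m$ is bounded on $L^p(G)$ if and only if $m(\ell)$ depends only
on the restriction of $\ell$ to the center $\fz$ and is an $L^p$-multiplier of
$\fz$. Thus neither smoothness nor decay of $m$ helps, once $m$ distinguishes
orbits with the same central character.

Two lines of earlier work lead to the question. (i) On compact Lie groups
central multipliers have been studied since the papers of
N.~Weiss~\cite{We72}, Coifman and G.~Weiss~\cite{CW74}, and
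Strichartz~\cite{Str74}, largely by comparison with invariant multipliers on
the Lie algebra. For nilpotent groups Howe~\cite{Ho77} conjectured such a
comparison on the Schwartz space, and Jenkins~\cite{Je88} proved it. On $L^1$
a central multiplier is a central measure, and Greenleaf, Moskowitz, and
Rothschild~\cite{GMR74} showed that on a connected group such a measure is
carried by the bounded conjugacy classes. For nilpotent groups this left the
exponents $1<p<\infty$, $p\neq 2$, where the kernels need not be measures. We
know of no general result in this range, nor of a conjectured answer in print.

(ii) On $\bR^n$ a large symmetry group can prevent $L^p$-boundedness.
Prompted by conjectures of Rivi\`ere and Strichartz, Kenig and
Tomas~\cite{KT79,KT80} used Fefferman's method for the ball~\cite{Fe71} to
show that functions of certain quadratic polynomials, for instance
$(\xi_1-\xi_2^2+i)\inv$, are multipliers only for $p=2$. Kobayashi and
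Nilsson~\cite{KN08} began a systematic study of multipliers with large
symmetry and decided the $L^p$-boundedness for several families. These results
are the closest predecessors of ours. They concern Euclidean convolutions,
whereas the kernel of a central multiplier need not live on an abelian
subgroup.

Our main result, Theorem~\ref{main}, covers both settings. Let a Lie group $G$
act transitively on $G/H$ and let $N$ be a simply connected nilpotent normal
subgroup. Under two mild topological conditions, the kernel of an invariant
operator on $L^p(G/H)$, $p\neq2$, can only link points that have the same
stabilizer in $N$. Besides the answer above we obtain the $L^p$-version of
Howe's comparison for all exponential groups, the commutant of all monomial
representations of nilpotent groups, and the $L^p$-spectrum of Casimir
operators. The theorem gives no information on semisimple groups, where $N$ is
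trivial.

The proof uses nothing about the operator except its invariance. If two points
have different stabilizers, then a suitable quotient of a subgroup of $N$ acts
near them by planar shears. Sheared copies of a single function can be arranged
along a Besicovitch family of lines, so that they overlap heavily while their
images do not. The combination of a square function estimate with a Besicovitch
set is Fefferman's, and the averaging over F\o lner sets is modeled on
transference~\cite{He71}. What we add is the reduction of a general action to
planar shears.

Section~2 collects the definitions and tools, and Section~3 contains the
support theorem and its proof. In Section~4 we derive the consequences and
compute the central multipliers of several concrete groups. An appendix
contains the construction of the lines.

All Lie groups are second countable, but not necessarily connected, and
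``simply connected'' includes connected. We will use freely that in a simply
connected nilpotent Lie group the exponential map is bijective and that all
connected Lie subgroups are closed and simply connected~\cite{CG90}.

\section{Invariant Operators}

Let $H$ be a closed subgroup of a Lie group $G$ and let $\chi$ be a continuous
unitary character of $H$. Set $\delta_{G/H}(h)=|\det \Ad_{\fg/\fh}(h)|$. A
function $u$ on $G$ with $u(xh)=\delta_{G/H}(h)u(x)$ is a density on $G/H$,
and its integral $\int_{G/H}u$ is invariant under left translations.

\subsection{Induced representations on $L^p$}
For $1\leq p<\infty$ the space $L^p(G/H,\chi)$ consists of the measurable
functions on $G$ with
$$
f(xh)=\chi(h)\inv\,\delta_{G/H}(h)^{1/p}f(x)\qquad\text{and}\qquad
\|f\|_p^p=\int_{G/H}|f|^p<\infty\,.
$$
The group acts isometrically by $\pi(g)f(x)=f(g\inv x)$. We write
$\cC_p(G/H,\chi)$ for the algebra of bounded operators commuting with $\pi$,
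and $\cD(G/H,\chi)$ for the dense subspace of smooth $f$ with compact support
modulo $H$. For $p>1$ the adjoint of $T\in\cC_p(G/H,\chi)$ with respect to the
pairing $\int_{G/H}f_1\overline{f_2}$ belongs to $\cC_{p'}(G/H,\chi)$.

Let $T\in\cC_p(G/H,\chi)$ and $f\in\cD(G/H,\chi)$. Since $f$ is a
$C^\infty$-vector of $\pi$, so is $Tf$. All derivatives of $Tf$ along
right-invariant vector fields are therefore locally in $L^p$, and $Tf$ is a
smooth function by the Sobolev embedding. The \emph{kernel} of $T$ is the
functional $\kappa_T(f)=Tf(e)$. It determines $T$ by
\begin{equation}\label{kernel}
Tf(x)=\kappa_T\big(\pi(x\inv)f\big)\,.
\end{equation}
The support of $\kappa_T$, viewed as a closed $H$-bi-invariant subset of $G$,
is denoted by $\supp T$. By \eqref{kernel} and the density of test functions,
\begin{equation}\label{offdiag}
1_B\,T\,1_A=0
\end{equation}
whenever $A,B\subseteq G/H$ are compact and $x\inv y\notin\supp T$ for all
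$xH\in B$, $yH\in A$. Conversely, if \eqref{offdiag} holds for neighborhoods
$B$ of $xH$ and $A$ of $yH$, then $x\inv y\notin\supp T$. In particular
$\supp T^*=(\supp T)\inv$.

\subsection{Operators supported on a subgroup}
Let $S$ be a closed subgroup containing $H$. For a function $f$ as above and
$g\in G$ put
$$
f_g(s)=\delta_{G/S}(s)^{-1/p}f(gs)\,,\qquad s\in S\,.
$$
Then $f_g$ transforms like an element of $L^p(S/H,\chi)$, the function
$g\mapsto\|f_g\|_p^p$ is a density on $G/S$, and Fubini's theorem reads
\begin{equation}\label{fubini}
\|f\|_p^p=\int_{G/S}\|f_g\|_p^p\,.
\end{equation}
The following fact is well known for convolution operators, i.e., for
$H=\{e\}$; see~\cite{De11}.

\begin{prop}\label{restrict}
Assume that $T\in\cC_p(G/H,\chi)$ and $\supp T\subseteq S$.

(i) $T$ commutes with the multiplication by every bounded Borel function on
$G/S$.

(ii) There is a unique $T_S\in\cC_p(S/H,\chi)$ such that $(Tf)_g=T_Sf_g$ for
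all $f\in\cD(G/H,\chi)$ and $g\in G$. Moreover $\supp T_S=\supp T$ and
$\|T_S\|=\|T\|$.

(iii) Every element of $\cC_p(S/H,\chi)$ arises in this way.
\end{prop}

\begin{proof}
(i) If $E,F\subseteq G/S$ are disjoint and compact, then $1_ET1_F=0$ by
\eqref{offdiag}. By inner regularity the same holds for disjoint Borel sets.
Hence $T$ commutes with all $1_E$.

(ii) Let $f\in\cD(G/H,\chi)$. Apply \eqref{fubini} to $1_ETf=T(1_Ef)$ for all
$E$. This gives
$$
\|(Tf)_g\|_p\leq\|T\|\,\|f_g\|_p
$$
for almost all $g$. The right-hand side is continuous in $g$, and the
left-hand side is lower semicontinuous by Fatou's lemma. So the inequality
holds for all $g$. Since $f\mapsto f_e$ maps $\cD(G/H,\chi)$ onto
$\cD(S/H,\chi)$, the rule $T_Sf_e=(Tf)_e$ defines an operator of norm at most
$\|T\|$. From $f_g=(\pi(g\inv)f)_e$ we get $(Tf)_g=T_Sf_g$. For $g\in S$ the
function $f_g$ is the translate $f_e(g\,\cdot)$ times the constant
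$\delta_{G/S}(g)^{1/p}$, so $T_S$ is invariant. The supports agree because
$\kappa_T(f)=\kappa_{T_S}(f_e)$, and $\|T\|\leq\|T_S\|$ follows from
\eqref{fubini}.

(iii) A Borel section of $G\to G/S$ identifies $L^p(G/H,\chi)$ with the
$L^p$-space of functions on $G/S$ with values in $L^p(S/H,\chi)$. There
$\pi(g)$ permutes the fibers and acts between them by multiples of
translations from $S$. An element of $\cC_p(S/H,\chi)$, applied in each fiber,
is therefore the required operator.
\end{proof}

\subsection{Square functions and lines}
We need two analytic tools. The first is the inequality of Marcinkiewicz and
Zygmund~\cite{MZ39}: every bounded operator $T$ on an $L^p$-space,
$1\leq p<\infty$, satisfies
\begin{equation}\label{mz}
\Big\|\Big(\sum_{i=1}^n|Tf_i|^2\Big)^{1/2}\Big\|_p\leq\|T\|\,
\Big\|\Big(\sum_{i=1}^n|f_i|^2\Big)^{1/2}\Big\|_p\,.
\end{equation}
The second is a Besicovitch family in which \emph{every} cross section over
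$[0,1]$ is compressed.

\begin{prop}\label{lines}
Let $b\geq2$ be an integer and $n=b^b$. There exist affine functions
$\lambda_1,\dots,\lambda_n:\bR\to\bR$ such that the intervals
$I_i(t)=(\lambda_i(t)-\frac12,\lambda_i(t)+\frac12)$ have the following
properties.

(i) For $0\leq t\leq1$ their union has measure at most $2n/b$.

(ii) For $t\geq2$ they are pairwise disjoint.
\end{prop}

This is a rescaled form of the construction in Wolff's survey~\cite{Wo99},
which goes back to Sawyer. It is verified in the appendix.

\section{The Support Theorem}

\begin{tm}\label{main}
Let $G$ be a Lie group, $H$ a closed subgroup with a unitary character $\chi$,
and $N$ a closed, normal, simply connected nilpotent subgroup of $G$. Assume
that $H\cap N$ is connected and that $HN$ is closed. Set
$$
S=\{g\in G: g\inv(H\cap N)g=H\cap N,\ \ \chi(g\inv kg)=\chi(k)
\text{ for all }k\in H\cap N\}\,.
$$
If $1\leq p<\infty$ and $p\neq2$, then every $T\in\cC_p(G/H,\chi)$ is
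supported in $S$. Consequently $T\mapsto T_S$ is an isometric isomorphism from
$\cC_p(G/H,\chi)$ onto $\cC_p(S/H,\chi)$.
\end{tm}

Observe that $\Ad(n)$ is unipotent on $\fg$ for $n\in N$, because $\fn$ is a
nilpotent ideal. Hence $\delta_{G/H}=1$ on $H\cap N$.

\subsection{One abelian layer}
The analytic part of the proof is contained in the next statement.

\begin{prop}\label{layer}
Let $M\subseteq L$ be closed, normal, simply connected nilpotent subgroups of
$G$ such that $L/M$ is abelian. Assume that $HL$ is closed, that $K=H\cap L$
is connected, and that $K_0=H\cap M$ is normal in $G$. Let $V$ be the image of
$K$ in the vector group $E=L/M=\fl/\fm$.

If $1\leq p<2$ and $T\in\cC_p(G/H,\chi)$, then $\Ad(g)V=V$ for all
$g\in\supp T$.
\end{prop}

\begin{proof}
Suppose that $g_0\in\supp T$ and $\Ad(g_0)V\neq V$. We write $q=p/2<1$ and
$\pr:L\to E$ for the quotient map.

\emph{Step 1. The shears.} The fibers of $G/H\to Y:=G/HL$ are the orbits of
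$L$. Since $H$ normalizes $K$ and $L$ acts trivially on $E$, the subspace
$V_y=\Ad(x)V$ depends only on $y=xHL$. Let $y_0=g_0HL$ and $y_1=HL$.

The subspaces $V_{y_0}$ and $V_{y_1}$ are distinct and have the same
dimension. Choose a common complement $E'$ and a vector
$v\in V_{y_0}\setminus V_{y_1}$. Then $v=v_1+v'$ with $v_1\in V_{y_1}$ and
$0\neq v'\in E'$. Fix a linear form $\zeta$ on $E'$ with $\zeta(v')=2$, and
set $e_2=v'/2$ and $e_1=v+e_2/2$.

For $y$ near $y_0$ or $y_1$ we still have $E=V_y\oplus E'$. Let $\varphi_y$ be
the linear form on $E$ that vanishes on $V_y$ and equals $\zeta$ on $E'$, and
let $\tau(y)=\varphi_y(e_1)$. Then $\tau$ is continuous,
$\tau(y_0)=\frac12$, and $\tau(y_1)=\frac52$. We choose relatively compact
open neighborhoods $U_0$ of $y_0$ and $U_1$ of $y_1$ such that
$$
0\leq\tau\leq1\ \text{ on }U_0\,,\qquad \tau\geq2\ \text{ on }U_1\,.
$$
We take them so small that $\varphi_y$ and a smooth section $\sigma$ of
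$G\to Y$ are defined near the closure of $U=U_0\cup U_1$. The homomorphisms
$\psi_y=\varphi_y\circ\pr:L\to\bR$ satisfy
\begin{equation}\label{shear}
\psi_y(l)=\alpha\,\tau(y)+\beta\qquad\text{if }\ \pr(l)=\alpha e_1+\beta e_2\,.
\end{equation}

\emph{Step 2. Coordinates.} Let $J=\pr\inv(\ker\zeta)$. This is a connected
normal subgroup of $L$ containing $M$, and $W=J/K_0$ is a connected nilpotent
Lie group. The stabilizer of $\sigma(y)H$ in $L$ is
$K_y=\sigma(y)K\sigma(y)\inv$, and $\pr(K_y)=V_y$. Since
$\ker\varphi_y=V_y\oplus\ker\zeta$ and $K_0$ is normal in $G$, we have
$$
\ker\psi_y=JK_y\,,\qquad J\cap K_y=M\cap K_y=K_0\,.
$$
Choose $X\in\fl$ with $\pr(\exp X)=e_2$, so that $\psi_y(\exp zX)=z$. Then
$$
(y,w,z)\mapsto w\,\exp(zX)\,\sigma(y)H
$$
is a diffeomorphism from $U\times W\times\bR$ onto the part of $G/H$ above
$U$. In these coordinates $J$ acts by left translations on $w$. An arbitrary
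$l\in L$ acts by
\begin{equation}\label{action}
(y,w,z)\mapsto\big(y,\ lwl\inv\,\omega,\ z+\psi_y(l)\big)\,,
\end{equation}
where $\omega=\omega(l,y,z)\in W$ does not depend on $w$. Conjugation by $l$
is unipotent on the Lie algebra of $W$, and $W$ is unimodular. So
$w\mapsto lwl\inv\omega$ preserves the Haar measure $dw$, and $dw\,dz$ is
$L$-invariant.

As $\delta_{G/H}=1$ on $K$, densities and the moduli $|f|$ of functions in
$L^p(G/H,\chi)$ are right $K$-invariant. We regard them as functions of
$(y,w,z)$ by evaluating at $w\exp(zX)\sigma(y)$. Then $|\pi(l)f|$ is the
translate of $|f|$ under \eqref{action}. The integral of a density $u$ over
the part of $G/H$ above $U$ is an integral against a smooth positive measure
in $(y,w,z)$. This measure is $L$-invariant and $L$ is transitive on the
fibers. Therefore the integral equals
$$
\int_U\int_\bR\int_W u(y,w,z)\,dw\,dz\,d\nu(y)
$$
for a smooth positive measure $\nu$ with $\nu(U)<\infty$.

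For $\Phi\geq0$ we set $\Phi^\flat(y,z)=\int_W\Phi(y,w,z)\,dw$. By
\eqref{action},
\begin{equation}\label{flat}
\big(|\pi(l)f|^2\big)^\flat(y,z)=\big(|f|^2\big)^\flat\big(y,z-\psi_y(l)\big)\,.
\end{equation}

\emph{Step 3. Removing the variable $w$.} Let $f_1,\dots,f_n\in\cD(G/H,\chi)$
be supported above $U_0$, and put $\Phi=\sum|f_i|^2$ and $\Psi=\sum|Tf_i|^2$.
We claim that
\begin{equation}\label{mixed}
\int_{U_1}\int_\bR(\Psi^\flat)^q\,dz\,d\nu\leq
\|T\|^p\int_{U_0}\int_\bR(\Phi^\flat)^q\,dz\,d\nu\,.
\end{equation}
Let $B_R$ be the $R$-th power of a compact symmetric neighborhood of the
identity in $W$. Partition $B_R$ into small Borel sets $\Omega_k$, choose
$j_k\in J$ with image in $\Omega_k$, and apply \eqref{mz} to the functions
$|\Omega_k|^{1/2}\pi(j_k)f_i$. Since $T$ commutes with $\pi(j_k)$, the two
square functions are Riemann sums of the continuous functions $\Psi$ and
$\Phi$. Now refine the partition, with Fatou's lemma on the left and dominated
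convergence on the right. We obtain
\begin{multline*}
\int_{U_1}\int_\bR\int_W\Big(\int_{B_Rw}\Psi(y,w',z)\,dw'\Big)^q dw\,dz\,d\nu\\
\leq\|T\|^p\int_{U_0}\int_\bR\int_W
\Big(\int_{B_Rw}\Phi(y,w',z)\,dw'\Big)^q dw\,dz\,d\nu\,.
\end{multline*}
Take $r$ so large that $\Phi(y,w',z)=0$ for $w'\notin B_r$, and let $R>r$. On
the right the innermost integral is at most $\Phi^\flat(y,z)$ and vanishes for
$w\notin B_{R+r}$. On the left we have $B_r\subseteq B_Rw$ for $w\in B_{R-r}$.
Consequently
$$
\int_{U_1}\int_\bR\Big(\int_{B_r}\Psi\,dw'\Big)^q dz\,d\nu\leq
\|T\|^p\,\frac{|B_{R+r}|}{|B_{R-r}|}
\int_{U_0}\int_\bR(\Phi^\flat)^q\,dz\,d\nu\,.
$$
Since $W$ has polynomial growth,
$\liminf_{R\to\infty}|B_{R+r}|/|B_{R-r}|=1$. Letting $r\to\infty$ afterwards
proves \eqref{mixed}.

\emph{Step 4. The contradiction.} Because $g_0\in\supp T$, there is an
$f\in\cD(G/H,\chi)$ supported above $U_0$ with $Tf(e)\neq0$. The function
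$F_0=(|f|^2)^\flat$ is bounded with compact support, and $F_1=(|Tf|^2)^\flat$
is positive on a non-empty open subset of $U_1\times\bR$. So we can fix
$\rho>0$ such that $F_0(y,z)=0$ for $|z|\geq\rho/2$ and
$$
\gamma:=\int_{U_1}\int_{|z|<\rho/2}F_1(y,z)^q\,dz\,d\nu(y)>0\,.
$$
Let $\lambda_1,\dots,\lambda_n$ be the functions of Proposition~\ref{lines}.
By \eqref{shear} there are $l_i\in L$ with
$\psi_y(l_i)=\rho\lambda_i(\tau(y))$ for all $y\in U$. The functions
$f_i=\pi(l_i)f$ are supported above $U_0$, and $Tf_i=\pi(l_i)Tf$. By
\eqref{flat} the quantities in \eqref{mixed} are
$$
\Phi^\flat(y,z)=\sum_{i=1}^nF_0\big(y,z-\rho\lambda_i(\tau(y))\big),\qquad
\Psi^\flat(y,z)=\sum_{i=1}^nF_1\big(y,z-\rho\lambda_i(\tau(y))\big).
$$
For $y\in U_1$ the intervals $\rho I_i(\tau(y))$ are disjoint, so the
left-hand side of \eqref{mixed} is at least $n\gamma$. For $y\in U_0$ the
function $\Phi^\flat(y,\cdot)$ vanishes outside a set of measure $2\rho n/b$,
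and its integral is at most $n\rho\|F_0\|_\infty$. H\"older's inequality gives
$$
\int_\bR\Phi^\flat(y,z)^q\,dz\leq
\Big(\frac{2\rho n}{b}\Big)^{1-q}\big(n\rho\|F_0\|_\infty\big)^q\,.
$$
Thus \eqref{mixed} implies
$$
\gamma\leq 2\rho\,\|T\|^p\,\nu(U_0)\,\|F_0\|_\infty^q\;b^{q-1}
\qquad\text{for all }b\geq2\,.
$$
This is impossible, since $q<1$.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}
The set $S$ is a closed subgroup containing $H$, and
$\supp T^*=(\supp T)\inv$. By duality we may thus assume that $1\leq p<2$.

We first check that $HL$ is closed for every connected Lie subgroup $L$ of $N$
that is normalized by $H$. The multiplication map $H\ltimes N\to HN$ is a
surjective homomorphism of Lie groups, hence open. The preimage of $HL$ is
$H\ltimes(H\cap N)L$. It is closed, because $(H\cap N)L$ is a connected Lie
subgroup of $N$. So $HL$ is closed in $HN$, and hence in $G$.

Let $G_1$ be the smallest closed subgroup containing $H$ and $\supp T$, and
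let $N_1$ be the identity component of $N\cap G_1$. Then $H\cap N_1=H\cap N$,
and $HN_1$ is closed. By Proposition~\ref{restrict} we may replace $G,N,T$ by
$G_1,N_1,T_{G_1}$. In other words, we may assume that
\begin{equation}\label{gen}
H\text{ and }\supp T\text{ generate a dense subgroup of }G\,.
\end{equation}

We claim that $\fh\cap\fn$ is then $\Ad(G)$-invariant. If not, choose an
$\Ad(G)$-invariant subalgebra $\fl\subseteq\fn$ of minimal dimension such that
$\fh\cap\fl$ is not $\Ad(G)$-invariant. The subalgebra $\fm=[\fl,\fl]$ is
invariant and strictly smaller, so $\fh\cap\fm$ is invariant. Put $L=\exp\fl$
and $M=\exp\fm$. Since $H\cap N=\exp(\fh\cap\fn)$, the group
$H\cap L=\exp(\fh\cap\fl)$ is connected and $H\cap M=\exp(\fh\cap\fm)$ is
normal in $G$. Proposition~\ref{layer} now shows that the subalgebra
$$
\fl'=(\fh\cap\fl)+[\fl,\fl]
$$
is invariant under $\supp T$. It is also invariant under $H$, and hence under
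$G$ by \eqref{gen}. Since $\fh\cap\fl'=\fh\cap\fl$, minimality forces
$\fl'=\fl$. But a subalgebra of a nilpotent Lie algebra that maps onto the
abelianization is the whole algebra. So $\fh\cap\fl=\fl$ is invariant, a
contradiction.

Thus $H\cap N$ is normal in $G$, and each $k\in H\cap N$ acts by a
multiplication:
$$
\pi(k)f(x)=\chi(x\inv kx)\,f(x)\,.
$$
From $\kappa_T(\pi(k)f)=(\pi(k)Tf)(e)=\chi(k)\kappa_T(f)$ we see that
$\kappa_T$ is annihilated by the smooth function
$x\mapsto\chi(x\inv kx)-\chi(k)$. This function must vanish on $\supp T$. So
$\supp T\subseteq S$, and the last assertion is
Proposition~\ref{restrict}. \qed

\section{Consequences and concrete examples}

In this section $1\leq p<\infty$ and $p\neq2$. A distribution $\kappa$ on a
Lie group $G$ is an \emph{$L^p$-convolutor} if
$$
T_\kappa f(x)=\langle\kappa,f(x\,\cdot)\rangle
$$
is bounded on $L^p(G)$ with respect to the left Haar measure. The operators
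$T_\kappa$ are the elements of $\cC_p(G/\{e\},1)$. Such an operator is
bi-invariant if and only if
$\langle\kappa,f(g\cdot g\inv)\rangle=\langle\kappa,f\rangle$ for all
$g\in G$. In this case we call $\kappa$ central.

\subsection{Bi-invariant operators}

\begin{tm}\label{bi}
Let $N$ be a closed, normal, simply connected nilpotent subgroup of a Lie
group $G$, and let $C$ be its centralizer in $G$. The bi-invariant bounded
operators on $L^p(G)$ are precisely the operators
$$
Tf(x)=\big\langle\kappa_0,f(x\,\cdot)|_C\big\rangle\,,
$$
where $\kappa_0$ is an $L^p$-convolutor on $C$ that is invariant under
conjugation by $G$. The norm of $T$ equals the norm of $T_{\kappa_0}$ on
$L^p(C)$.
\end{tm}

\begin{proof}
Let $H$ be the diagonal of $G\times G$, and identify $(G\times G)/H$ with $G$
by $(a,b)\mapsto ab\inv$. The representation $\pi$ for $\chi=1$ becomes the
two-sided regular representation on $L^p(G)$, normalized to be isometric. The
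group $H\cap(N\times N)$ is the diagonal of $N$ and is connected. The group
$H(N\times N)=\{(a,b):ab\inv\in N\}$ is closed. A pair $(a,b)$ normalizes the
diagonal of $N$ if and only if $ab\inv\in C$. By Theorem~\ref{main} the kernel
of a bi-invariant operator is therefore supported in $C$.

Now apply Proposition~\ref{restrict} to $\{e\}\subseteq C\subseteq G$. As $C$
is normal, $\delta_{G/C}=1$, and we obtain the formula, the equality of norms,
and the converse. The kernel of $T$ is central exactly when $\kappa_0$ is
$G$-invariant.
\end{proof}

If $G$ is simply connected, we may take for $N$ its nilradical. The Lie
algebra $\fc$ is then the direct sum of the center $\fz(\fn)$ of $\fn$ and a
semisimple ideal. For solvable $G$ we simply have $\fc=\fz(\fn)$.

Now let $G$ be simply connected and nilpotent. For a bounded measurable
$\Ad^*$-invariant function $m$ on $\fg^*$ the operator $T_m$ is defined on
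$L^2(G)$ by $\pi_\ell(T_mf)=m(\ell)\pi_\ell(f)$, where $\pi_\ell$ is the
Kirillov representation of $\ell\in\fg^*$~\cite{CG90}. We can now answer the
question of the introduction.

\begin{cor}\label{nil}
The operator $T_m$ is bounded on $L^p(G)$ if and only if
$$
m(\ell)=m_0(\ell|_\fz)\qquad\text{for almost all }\ell\in\fg^*\,,
$$
where $m_0$ is a Fourier multiplier of $L^p(\fz)$. The norms of $T_m$ and of
$m_0$ coincide, and there are no other bi-invariant operators on $L^p(G)$.
\end{cor}

\begin{proof}
Take $N=G$ in Theorem~\ref{bi}. Then $C=\exp\fz$, and the invariance condition
is void. The convolutors of $C$ are the Fourier multipliers $m_0$ of $\fz$.
Convolution along $C$ with multiplier $m_0$ acts in $\pi_\ell$ by the value of
$m_0$ at the central character, which is given by $\ell|_\fz$.
\end{proof}

By the theorem of Moore and Wolf~\cite{MW73}, the generic orbits are the
affine spaces $\ell+\fz^\perp$ precisely when $G$ has square-integrable
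representations modulo its center. For these groups every invariant $m$ is a
function of $\ell|_\fz$. For all other nilpotent groups the corollary excludes
multipliers that exist on $L^2$.

\subsection{Monomial representations}
Let $G$ be simply connected and nilpotent, $\ell\in\fg^*$, and $\fh$ a
subalgebra subordinate to $\ell$, i.e., $\ell([\fh,\fh])=0$. Let $H=\exp\fh$
and $\chi(\exp X)=e^{2\pi i\ell(X)}$.

\begin{cor}\label{mono}
Let $S$ be the connected subgroup with Lie algebra
$$
\mathfrak s=\{X\in\fg:[X,\fh]\subseteq\fh\cap\ker\ell\}\,.
$$
Then $\cC_p(G/H,\chi)$ is isometrically isomorphic to $\cC_p(S/H,\chi)$, the
algebra of twisted convolution operators on $L^p$ of the group $S/H$. It
consists of the scalars if and only if $\fh$ is not properly contained in a
subalgebra subordinate to $\ell$.
\end{cor}

\begin{proof}
Apply Theorem~\ref{main} with $N=G$. The stabilizer of $(H,\chi)$ is an
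algebraic subgroup of the unipotent group $G$, hence connected, and its Lie
algebra is $\mathfrak s$. If $S=H$, the commutant is $\bC$. If $S\neq H$,
right translation by an element of $S\setminus H$ is a non-scalar invariant
operator.

For $X\in\mathfrak s\setminus\fh$ the subalgebra $\fh+\bR X$ is subordinate to
$\ell$. Conversely, if $\fh'\supsetneq\fh$ is subordinate to $\ell$, then the
normalizer of $\fh$ in $\fh'$ is strictly larger than $\fh$ and lies in
$\mathfrak s$.
\end{proof}

On $L^2$ the commutant is trivial only if $\fh$ has maximal \emph{dimension}
among the subordinate subalgebras~\cite{CG90}. On $L^p$ it suffices that $\fh$
is maximal under inclusion. For example, take the Engel algebra with
$[X,Y_1]=Y_2$, $[X,Y_2]=Y_3$, the functional $\ell=Y_3^*$, and
$\fh=\mathrm{span}\{X,Y_3\}$. Then $\mathfrak s=\fh$, although polarizations
have dimension three. Here $L^2(G/H,\chi)=L^2(\bR^2)$, and its commutant
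consists of the multipliers that are constant on the translates of a parabola
along its axis. None of them is bounded on $L^p$ unless it is constant. This is
the phenomenon found by Kenig and Tomas.

\subsection{Comparison with the Lie algebra}
We first record the Euclidean case of Theorem~\ref{main}.

\begin{cor}\label{euclid}
Let $\Gamma\subseteq\mathrm{GL}(n,\bR)$ be generated by unipotent one-parameter
subgroups. Then every $\Gamma$-invariant $L^p$-convolutor on $\bR^n$ is the
extension of an $L^p$-convolutor on the subspace of $\Gamma$-fixed vectors.
\end{cor}

\begin{proof}
Let $H\subseteq\Gamma$ be a unipotent one-parameter group. The group
$G=N=\bR^n\rtimes H$ is nilpotent, and $G/H=\bR^n$. A vector normalizes $H$ if
and only if it is fixed by $H$. By Theorem~\ref{main} the convolutor is
supported in the fixed space of each such $H$, and hence in their
intersection. Now use Proposition~\ref{restrict}.
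\end{proof}

The next statement is the $L^p$-version of the theorem of Howe and Jenkins. It
holds for all exponential groups, i.e., for the solvable groups whose
exponential map is a diffeomorphism.

\begin{tm}\label{howe}
Let $G$ be an exponential Lie group, $u$ an $\Ad(G)$-invariant distribution on
$\fg$, and $\langle\kappa,f\rangle=\langle u,f\circ\exp\rangle$. Then $\kappa$
is an $L^p$-convolutor on $G$ if and only if $u$ is an $L^p$-convolutor on the
vector group $\fg$, and the two norms are equal.
\end{tm}

\begin{proof}
Let $N$ be the nilradical. Suppose that $\exp X$ centralizes $N$, so that
$e^{\ad X}=\mathrm{I}$ on $\fn$. As $\ad X$ has no non-zero purely imaginary
eigenvalues, $\ad X=0$ on $\fn$. Thus $C=\exp\fz(\fn)$.

If $\kappa$ is a convolutor, then by Theorem~\ref{bi} it is the extension of a
convolutor on $C$. If $u$ is a convolutor, then by Corollary~\ref{euclid} with
$\Gamma=\Ad(N)$ it is the extension of a convolutor on $\fz(\fn)$. The map
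$\exp:\fz(\fn)\to C$ is an isomorphism of groups. So in either case $u$ and
$\kappa$ are extensions of the same convolutor, and both norms equal its norm
by Proposition~\ref{restrict}.
\end{proof}

\subsection{Casimir operators}

\begin{cor}\label{spec}
Let $G$ be connected and $N,C$ as in Theorem~\ref{bi}. Let $D$ be a central
element of the enveloping algebra $U(\fg)$ that does not belong to $U(\fc)$.
Then the closure of $D|_{C_c^\infty(G)}$ in $L^p(G)$ has spectrum $\bC$.
\end{cor}

\begin{proof}
Suppose that $R=(D-\mu)\inv$ is bounded for some $\mu\in\bC$. Then $R$ is
bi-invariant. By Theorem~\ref{bi} and Proposition~\ref{restrict}(i) it
commutes with all $\phi\in C_c^\infty(G/C)$. For $f\in C_c^\infty(G)$ we get
$$
R(D-\mu)(\phi f)=\phi f=\phi R(D-\mu)f=R\big(\phi\,(D-\mu)f\big)\,,
$$
and therefore $D(\phi f)=\phi Df$. If $f$ vanishes on $C$, then near $e$ it is
a finite sum $\sum\phi_jf_j$ with $\phi_j(eC)=0$, and so $Df(e)=0$. This means
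that $D\in U(\fc)$, contrary to the assumption.
\end{proof}

\subsection{The free two-step group on three generators}
The brackets are $[X_1,X_2]=Z_3$, $[X_2,X_3]=Z_1$, $[X_3,X_1]=Z_2$. In the dual
coordinates $(\xi,\eta)\in\bR^3\times\bR^3$ the central multipliers of $L^2$
are the bounded functions of $\eta$ and $\xi\cdot\eta$. By
Corollary~\ref{nil} those of $L^p$ are the $L^p(\bR^3)$-multipliers
$m_0(\eta)$. In particular, the Casimir operator $D=\sum X_jZ_j$ is
essentially self-adjoint on $L^2$, but no non-constant function of $D$ is
bounded on $L^p$, and the spectrum of $D$ in $L^p$ is $\bC$.

\subsection{The oscillator group}
This is the simply connected group $\bH_1\rtimes\bR$ with brackets $[X,Y]=Z$,
$[A,X]=Y$, $[A,Y]=-X$. The centralizer of the Heisenberg group $N=\bH_1$ is
the center $C=\exp(\bR Z)\exp(2\pi\bZ A)$. So the central multipliers of $L^p$
are the convolutors of $\bR\times\bZ$. The wave operator $X^2+Y^2+2AZ$ of the
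bi-invariant Lorentz metric has $L^p$-spectrum $\bC$.

\subsection{Groups of affine maps}
Let $G=\bR^n\rtimes\Gamma$ with $\Gamma\subseteq\mathrm{GL}(n,\bR)$ closed. For
$N=\bR^n$ we have $C=N$. Thus the central multipliers of $L^p(G)$ are the
$\Gamma$-invariant Fourier multipliers of $L^p(\bR^n)$.

For the motion group, $\Gamma=\mathrm{SO}(n)$ with $n\geq2$, these are the
radial multipliers. When $n=3$, the projection onto a fixed helicity is
therefore unbounded on $L^p(G)$. For the Poincar\'e group,
$\Gamma=\mathrm{SO}_0(1,n-1)$ with $n\geq3$, Corollary~\ref{euclid} leaves only
the scalars.

For the $ax+b$ group and $1<p<\infty$ we obtain the span of the identity and
the Hilbert transform. This example shows that the centralizer in
Theorem~\ref{bi} cannot be replaced by the center, nor by the union of the
bounded conjugacy classes as in the case $p=1$.

\begin{rem}
The topological hypotheses cannot simply be omitted. Let $G$ be the quotient
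of $\bH_1$ by a lattice in its center. Average over the central circle and
then apply an arbitrary $L^p$-multiplier of the quotient $\bR^2$. The
resulting operator is bi-invariant and in general not supported in the center.
Hence $N$ must be simply connected in Theorem~\ref{bi}. Viewing $G$ as a
homogeneous space of $\bH_1\times\bH_1$, we see that $H\cap N$ must be
connected in Theorem~\ref{main}.
\end{rem}

\section*{Appendix}

Here is the proof of Proposition~\ref{lines}. We index the $n=b^b$ functions
by the strings $a\in\{0,\dots,b-1\}^b$ and set
$$
\lambda_a(t)=\sum_{j=1}^b\Big(t-\frac jb\Big)\,a_j\,b^{\,b-j}\,.
$$
Both properties rest on the identity
$\sum_{j>k}(b-1)b^{\,b-j}=b^{\,b-k}-1$.

(i) Let $0\leq t\leq1$ and choose $k\in\{1,\dots,b\}$ with $|t-k/b|\leq1/b$.
When $a_1,\dots,a_{k-1}$ are fixed, the values $\lambda_a(t)$ lie in an
interval of length
$$
\sum_{j\geq k}\Big|t-\frac jb\Big|(b-1)\,b^{\,b-j}\leq
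b^{\,b-k}+(b^{\,b-k}-1)\,.
$$
The corresponding intervals $I_a(t)$ are then contained in one interval of
length $2b^{\,b-k}$. There are $b^{\,k-1}$ choices of $a_1,\dots,a_{k-1}$, so
the union has measure at most $2b^{\,b-1}=2n/b$.

(ii) Let $t\geq2$, and let $k$ be the first index at which $a$ and $a'$
differ. Since $0<t-j/b\leq t-k/b$ for $j\geq k$, we find
$$
|\lambda_a(t)-\lambda_{a'}(t)|\geq
\Big(t-\frac kb\Big)\big(b^{\,b-k}-(b^{\,b-k}-1)\big)\geq1\,.
$$
Hence the open intervals $I_a(t)$ and $I_{a'}(t)$ are disjoint. \qed

\begin{thebibliography}{99}

\bibitem{CW74} R.~R. Coifman and G.~Weiss. Central multiplier theorems for
compact Lie groups. \emph{Bull. Amer. Math. Soc.}, 80:124--126, 1974.

\bibitem{CG90} L.~J. Corwin and F.~P. Greenleaf. \emph{Representations of
nilpotent Lie groups and their applications. Part I}. Cambridge University
Press, 1990.

\bibitem{De11} A.~Derighetti. \emph{Convolution operators on groups}.
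Springer, 2011.

\bibitem{Fe71} C.~Fefferman. The multiplier problem for the ball. \emph{Ann.
of Math. (2)}, 94:330--336, 1971.

\bibitem{GMR74} F.~P. Greenleaf, M.~Moskowitz, and L.~P. Rothschild. Unbounded
conjugacy classes in Lie groups and location of central measures. \emph{Acta
Math.}, 132:225--243, 1974.

\bibitem{He71} C.~Herz. The theory of $p$-spaces with an application to
convolution operators. \emph{Trans. Amer. Math. Soc.}, 154:69--82, 1971.

\bibitem{Ho77} R.~E. Howe. On a connection between nilpotent groups and
oscillatory integrals associated to singularities. \emph{Pacific J. Math.},
73:329--363, 1977.

\bibitem{Je88} J.~W. Jenkins. Bi-invariant Schwartz multipliers and local
solvability on nilpotent Lie groups. \emph{Bull. Amer. Math. Soc.},
19:291--294, 1988.

\bibitem{KT79} C.~E. Kenig and P.~A. Tomas. On conjectures of Rivi\`ere and
Strichartz. \emph{Bull. Amer. Math. Soc.}, 1:694--697, 1979.

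\bibitem{KT80} C.~E. Kenig and P.~A. Tomas. $L^p$ behavior of certain second
order partial differential operators. \emph{Trans. Amer. Math. Soc.},
262:521--531, 1980.

\bibitem{KN08} T.~Kobayashi and A.~Nilsson. Group invariance and $L^p$-bounded
operators. \emph{Math. Z.}, 260:335--354, 2008.

\bibitem{MZ39} J.~Marcinkiewicz and A.~Zygmund. Quelques in\'egalit\'es pour
les op\'erations lin\'eaires. \emph{Fund. Math.}, 32:115--121, 1939.

\bibitem{MW73} C.~C. Moore and J.~A. Wolf. Square integrable representations
of nilpotent groups. \emph{Trans. Amer. Math. Soc.}, 185:445--462, 1973.

\bibitem{Str74} R.~S. Strichartz. Multiplier transformations on compact Lie
groups and algebras. \emph{Trans. Amer. Math. Soc.}, 193:99--110, 1974.

\bibitem{We72} N.~J. Weiss. $L^p$ estimates for bi-invariant operators on
compact Lie groups. \emph{Amer. J. Math.}, 94:103--118, 1972.

\bibitem{Wo99} T.~Wolff. Recent work connected with the Kakeya problem. In
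\emph{Prospects in mathematics (Princeton, 1996)}, pages 129--162. Amer. Math.
Soc., 1999.

\end{thebibliography}

\end{document}
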